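\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\def\RR{{\mathbb R}}
\def\diff{{{\rm Diff}^+(S^1)}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\R{{\mathcal R}}
\def\X{{\mathcal X}}
\def\Tr{{\rm Tr}}
\def\id{{\rm id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Restricting positive energy representations of ${\rm Diff}^+(S^1)$
to the stabilizer of a Cantor set, and complete rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_E\subset\diff$ be the pointwise stabilizer of a closed set $E$.
How large can $E$ be, if the positive energy representations $U^c_h$ are to
remain irreducible and inequivalent on $G_E$? More generally, call $E$
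removable for a conformal net if the observables localized away from $E$
generate all local observables. For a single point, this is strong additivity.

It is shown that a conformal net is completely rational if and only if all
closed sets of sufficiently small Hausdorff dimension are removable, and that
one removable set of positive dimension is already enough. For $c<1$ it
follows that no information is lost on $G_E$ when the dimension of $E$ is
small. The restrictions are reducible when the dimension exceeds $(1-c)/4$,
while they can be irreducible in dimension $(1-c)/(5-c)$. For $c\geq 1$, they
are reducible for every set of positive dimension. The exact threshold for
$c<1$ is left open.
\end{abstract}

\section{Introduction}

We start from a question about representations of $\diff$, but the answer is a
theorem on chiral conformal QFT in general. The proofs use conformal nets and
modular theory. The facts that we need are collected in the next section.

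Suppose that no measurement can be made on a closed subset $E$ of the circle.
One would like to know whether anything is lost. For a conformal net $\A$, we
call $E$ {\it removable} if, for every interval $Q$, the algebra $\A(Q)$ is
generated by the observables localized in $Q\setminus E$. The removability of a
point is {\it strong additivity}. The Virasoro nets have this property for
$c\leq 1$ \cite{KL,Xu}, and fail to have it for $c>1$ \cite{BSM}.

Weiner \cite{W08} studied the corresponding problem for the irreducible
positive energy representations $U^c_h$ of $\diff$ and the stabilizer of
finitely many points. For $c\leq 1$ the restrictions are irreducible and
inequivalent, whereas for $c>2$ he found different lowest energies that cannot
be told apart after a single point has been fixed. The one-point stabilizer was
further investigated by Tanimoto \cite{Tan}.

Finite sets, however, do not see the main dividing line of the theory. A net is
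{\it completely rational} if its two-interval inclusion has finite index; its
sectors then form a modular tensor category \cite{KLM}. Longo and Xu \cite{LX}
proved that a finite index forces strong additivity. The converse is false, as
shown by the $U(1)$-current and by the Virasoro net with $c=1$. So we ask:

- which infinite closed sets are removable?

- can complete rationality itself be recognized from the removable sets?

\noindent For free fields the first question reduces to classical analysis. For
the $U(1)$-current, say, it leads to the sets of zero logarithmic capacity. The
erasure of Cantor sets has also been discussed for holographic codes
\cite{PP}, and the role of the lowest scaling dimension in error correction
was pointed out in \cite{SHZ}. We know of no earlier theorem on perfect sets for
general conformal nets.

The main result of this paper (Theorem \ref{main}) is that for every conformal
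net the following conditions are equivalent.
\begin{itemize}
\item[(i)] The net is completely rational.
\item[(ii)] All closed sets of sufficiently small Hausdorff dimension are
removable.
\item[(iii)] Some closed set of positive Hausdorff dimension is removable.
\item[(iv)] The net is strongly additive, and the lowest energies of its
non-vacuum sectors are bounded away from zero.
\end{itemize}
Thus the Longo--Xu theorem can be strengthened from points to sets of positive
dimension, and in this form it has a converse. Moreover, if $h\leq 1/2$ is the
smallest of the lowest energies in (iv), then the supremum of the dimensions of
removable sets lies between $2h/(1+2h)$ and $2h$.

For $\diff$ (Corollary \ref{cor:diff}) this separates $c<1$ from $c=1$, which
finite sets cannot do. For $c<1$ the two bounds are $(1-c)/(5-c)$ and
$(1-c)/4$. They are $1/9$ and $1/8$ at $c=1/2$, and their ratio tends to one as
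$c\to 1$. We do not determine the exact supremum. Nor do we decide whether
{\it all} sets of smaller dimension are removable.

The proof has three parts.

- A charged field of dimension $h$ can be smeared with any measure of finite
$2h$-energy. This gives operators localized on $E$ (Section \ref{sec:cap}).

- The information hidden in a set is measured by a quantity which is
subadditive, and which contracts linearly when the set is seen from further
away (Sections \ref{sec:two} and \ref{sec:small}). The scheme is modelled on
broadcasting on trees \cite{EKPS}, and the norm is suggested by the weighted
variation norms used for Markov chains.

- Strong additivity produces almost invariant vectors, and a gap turns them
into an invariant one (Section \ref{sec:gap}). This follows the proof that an
amenable group with property (T) is compact. It uses the twisted soliton of
\cite{LX} and the description of conjugate charges by reflection \cite{GL}.

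\section{Preliminaries}

An {\bf interval} is a nonempty, nondense open arc $I\subset S^1$. We write $I'$
for the interior of its complement, $I\Subset Q$ for $\overline I\subset Q$, and
$\dim$ for Hausdorff dimension. When convenient, $S^1$ is identified with
$\RR\cup\{\infty\}$. Scalar products are linear in the second variable.

A {\bf conformal net} $\A$ is an isotonous, local family of von Neumann algebras
$\A(I)$ on a separable Hilbert space $\H$. It is covariant under a positive
energy projective representation $U$ of $\diff$, with $U(\gamma)\in\A(I)$ for
$\gamma$ supported in $I$. Up to a phase there is a unique M\"obius invariant
unit vector $\Omega$, and it is cyclic; $\omega$ is the corresponding state. We
use freely the Reeh--Schlieder and Bisognano--Wichmann theorems, Haag duality,
additivity, type III factoriality \cite{FrG}, and the split property \cite{MTW}.

For an open set $O$, let $\A(O)$ be generated by the $\A(I)$ with $I\subset O$.
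A closed set $E$ is {\bf removable} if $\A(Q\setminus E)=\A(Q)$ for all
intervals $Q$. For $B\Subset Q$, the index of
\begin{equation}\label{twoint}
\A(B)\vee\A(Q')\subset \A(Q\setminus\overline B)'
\end{equation}
is denoted by $\mu$, and $\A$ is {\bf completely rational} if $\mu<\infty$. In
this case $\A$ is strongly additive \cite{LX} and has finitely many irreducible
sectors, all of finite dimension \cite{KLM}.

Representations of $\A$ are locally normal and act on separable spaces. Each of
them, say $\pi$, carries a projective representation $U_\pi$ of the universal
cover of $\diff$, given by $\pi(U(\gamma))$ on localized diffeomorphisms
\cite{DFK}. Its M\"obius part lifts to a unitary representation with conformal
Hamiltonian $L_0\geq 0$ \cite{W06}. An invariant vector generates a copy of the
vacuum representation.

Every representation is a direct integral of irreducible ones
\cite[Prop.~56]{KLM}. We put
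$$
h_\A=\inf\{\text{lowest energy of }\pi:\ \pi\text{ irreducible and not the
vacuum}\},
$$
with $\inf\emptyset=\infty$. So in any representation the spectrum of $L_0$ is
contained in $\{0\}\cup[\min(1,h_\A),\infty)$.

Disintegrating the restriction to the Virasoro subnet \cite{Car}, one obtains
the stress-energy operators $T_\pi(f)$, $f\in C^\infty(S^1,\RR)$. They are
self-adjoint, the domain of $L_0=T_\pi(1)$ is a common core, and on it they
depend linearly on $f$. For localized $f$ we have $T_\pi(f)=\pi(T(f))$. If
$f\geq0$, then $T(f)$ is bounded from below \cite{FH}.

In any representation, define $\Delta_I$ from the dilations of $I$, normalized
so that in the vacuum it is the modular operator of $(\A(I),\Omega)$. Then
$\Delta_{I'}=\Delta_I^{-1}$. We need three facts from \cite[Sect.~3]{BDL}. First,
\begin{equation}\label{mono}
\|\Delta_Q^s\xi\|\leq\|\Delta_I^s\xi\|
\qquad(I\subset Q,\ 0\leq s\leq 1/2,\ \xi\in D(\Delta_I^s)).
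\end{equation}
Second, a pair $B\Subset Q$ is M\"obius equivalent to
$(-e^{-\ell},e^{-\ell})\subset(-1,1)$ for a unique $\ell>0$, its
{\bf inner distance}, and there are M\"obius unitaries $u_1,u_2$ with
\begin{equation}\label{heat}
\Delta_Q^{1/4}\xi=u_1e^{-\ell L_0}u_2\Delta_B^{1/4}\xi
\qquad(\xi\in D(\Delta_B^{1/4})).
\end{equation}
Third, for a half circle $I$ and $s>0$ there is a M\"obius transformation $g_s$
with $g_sI\subset I$ such that
\begin{equation}\label{markov}
e^{-sL_0}\Delta_I^{1/4}\xi=\Delta_I^{1/4}U_\pi(g_s)\xi
\qquad(\xi\in D(\Delta_I^{1/4})).
\end{equation}

Suppose that $L_0\geq h_0>0$, and let $p_R$ be its spectral projection for
$[0,R]$. Along any one-parameter group of dilations $\delta_t$,
\begin{equation}\label{decay}
\|p_RU_\pi(\delta_t)p_R\|\to0\qquad(t\to\infty).
\end{equation}
Indeed, in the irreducible M\"obius representation of lowest weight $h$ the
finitely many matrix coefficients involved decay exponentially, uniformly for
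$h_0\leq h\leq R$.

Finally, let $\X_\pi(I)$ be the space of bounded operators $\H\to\H_\pi$ that
intertwine $\A(I')$, and let $\F_\pi(I)=\pi(\A(I'))'$. By Connes'
characterization of spatial derivatives \cite{Con}, there is a normal semifinite
faithful weight $\phi_I$ on $\F_\pi(I)$ with
\begin{equation}\label{spatial}
\phi_I(yy^*)=\|\Delta_I^{1/2}y\Omega\|^2\qquad(y\in\X_\pi(I)).
\end{equation}
The vectors $y\Omega$ for which this is finite form a core for $\Delta_I^{1/2}$.
For them we write
$$
[y]_I=\Delta_I^{1/4}y\Omega .
$$
In particular, $[V]_I$ is defined for $V\in\A(I)$. We use Haagerup's
$L^p$-spaces \cite{Terp}, and identify a normal functional with its density.

\section{Sets of positive capacity}\label{sec:cap}

A closed set $E$ has {\bf positive $s$-capacity} if it carries a probability
measure $\nu$ with $\iint|x-x'|^{-s}d\nu(x)d\nu(x')<\infty$. By Frostman's lemma,
this holds whenever $0<s<\dim E$.

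\begin{proposition}\label{prop:cap}
Let $\pi$ be an irreducible representation of a conformal net $\A$, with lowest
energy $h\in(0,1/2)$. Let $E$ have positive $2h$-capacity. Then $E$ is not
removable. Moreover, there is a perfect set $E_0\subset E$ such that the algebras
$\A(I)$, $I\subset S^1\setminus E_0$, act reducibly in every representation
of $\A$.
\end{proposition}
\begin{proof}
We may assume that the support $E_0$ of $\nu$ lies in a bounded interval
$Q\subset\RR$. It is perfect, since $\nu$ has no atoms.

Under the M\"obius group, a lowest energy vector of $\pi$ generates a copy of
$L^2(\RR_+,p^{2h-1}dp)$. In this standard model a real test function $f$ is
represented by its Fourier transform, and
\begin{equation}\label{kernel}
\langle\hat f,\hat g\rangle=\Gamma(2h)\iint
e^{i\pi h\,{\rm sgn}(x'-x)}\,\frac{f(x)g(x')}{|x-x'|^{2h}}\,dx\,dx' .
\end{equation}
If $f$ is supported in $I$, then $\|\Delta_I^{1/2}\hat f\|=\|\hat f\|$. For
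$I=\RR_+$ this is because $\Delta_I^{1/2}$ acts, up to a phase, by the analytic
continuation $\hat f(p)\mapsto\hat f(-p)$. The general case follows by
covariance. By our assumption, $\hat\nu$ is a nonzero vector of this space.

Mollify $\nu$ to get smooth functions $\nu_n$, supported in the
$1/n$-neighbourhood of $E_0$, with $\hat\nu_n\to\hat\nu$. This neighbourhood has
finitely many components $I$. Approximate the part of $\hat\nu_n$ belonging to
$I$ by a vector of $\X_\pi(I)\Omega$ in the graph norm of $\Delta_I^{1/2}$, and
add up. By (\ref{mono}) and (\ref{spatial}), we obtain $y_n\in\X_\pi(Q)$ with
$$
y_n\Omega\to\hat\nu,\qquad\sup_n\phi_Q(y_ny_n^*)<\infty .
$$
For any given $I\Subset S^1\setminus E_0$, the operator $y_n$ intertwines $\A(I)$
once $n$ is large.

Let $\mathfrak a$ be the $*$-algebra on $\H\oplus\H_\pi$ generated by the
operators $a\oplus\pi(a)$, with $a\in\A(I)$ and $I\Subset S^1\setminus E_0$. The
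vectors $\eta\in\H_\pi$ whose functional on $\F_\pi(Q)$ is dominated by a multiple
of $\phi_Q$ are dense. For these, $\|y_n^*\eta\|$ is bounded by a constant
$C_\eta$. So for $a\oplus b\in\mathfrak a$,
$$
|\langle\eta,b\hat\nu\rangle|=\lim_n|\langle y_n^*\eta,a\Omega\rangle|
\leq C_\eta\|a\Omega\| .
$$
Hence the closure of $\mathfrak a(\Omega\oplus\hat\nu)$ is the graph of an
operator $Y$, which is densely defined by the Reeh--Schlieder theorem. This graph
is invariant under $\mathfrak a$. Therefore the bounded operators
$Y1_{[0,k]}(|Y|)$ intertwine every $\A(I)$ with $I\subset S^1\setminus E_0$, and
their values on $\Omega$ tend to $\hat\nu\neq0$. If $E$ were removable, they would
intertwine $\pi$ with the vacuum representation, which is impossible.

Next, apply this construction to nonzero restrictions $\nu^1,\nu^2$ of $\nu$,
supported in intervals $Q_1,Q_2$ with disjoint closures. By (\ref{kernel}) we have
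$\langle\hat\nu^2,\hat\nu^1\rangle\neq0$. So there are $y^j\in\X_\pi(Q_j)$ such that
$Z=(y^2)^*y^1$ commutes with $\A(S^1\setminus E_0)$ and $\omega(Z)\neq0$.

Suppose that $Z$ is a scalar. Let $\delta_t$ be a group of dilations mapping $Q_1$
into itself for $t>0$. We can write $\delta_t=k_2k_1$ with $k_j$ supported in
$Q_j'$. Then $(y^2)^*U_\pi(\delta_t)y^1=ZU(\delta_t)$ up to a phase, and so
$|\langle y^2\Omega,U_\pi(\delta_t)y^1\Omega\rangle|=|Z|$ for all $t>0$. This
contradicts (\ref{decay}).

Thus $Z$ is not a scalar. Any representation can be localized in a component of
$S^1\setminus E_0$. It then maps the algebras in question into
$\A(S^1\setminus E_0)$, which commutes with $Z$.
\end{proof}

\section{The passage to two intervals}\label{sec:two}

In this section and the next one, $\A$ is completely rational. Its irreducible
sectors are labelled by $\lambda$, the vacuum being $\lambda=0$. The letter $C$
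denotes constants that depend only on $\A$.

The inclusion $\pi_\lambda(\A(I))\subset\F_\lambda(I)$ is irreducible and has finite
index. Let $\E_\lambda:\F_\lambda(I)\to\A(I)$ be its conditional expectation. The
modular groups of $\phi_I$ and $\omega\circ\E_\lambda$ agree on the subfactor, so by
irreducibility
$$
\phi_I=c_\lambda\,\omega\circ\E_\lambda
$$
for some constant $c_\lambda>0$. It does not depend on $I$, and $c_0=1$. In
particular $[y]_I$ is defined for all $y\in\X_\lambda(I)$. For $w\in\X_\lambda(I)$ and
positive $V\in\A(I)$, set
$$
w^V=\pi_\lambda(V^{1/2})\,w\,V^{1/2}\in\X_\lambda(I).
$$

\begin{lemma}\label{lem:norming}
Let $w$ run over the unit ball of $\X_\lambda(I)$, and $V$ over the positive
elements of $\A(I)$ with $\|[V]_I\|\leq1$. Then $\|[w^V]_I\|\leq C$, and
$$
\|\xi\|\leq C\sup_{w,V}|\langle[w^V]_I,\xi\rangle|\qquad(\xi\in\H_\lambda).
$$
Moreover, $w\mapsto[w]_I$ is continuous from the $\sigma$-weak to the weak topology.
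\end{lemma}
\begin{proof}
Let $\F$ be the commutant of $\A(I')$ on $\H\oplus\H_\lambda$, and write its elements
as matrices $(x_{ij})_{i,j=0,1}$. It contains $\A(I)$ diagonally. The functional
$\varphi=\omega\oplus\phi_I$ is preserved by the conditional expectation
$$
\E(x)=\frac{x_{00}+c_\lambda\E_\lambda(x_{11})}{1+c_\lambda}
$$
onto $\A(I)$. By the Pimsner--Popa inequality, $x\leq C\E(x)$ for $x\geq0$. By
(\ref{spatial}), $\H_\lambda$ is identified with the lower left corner of $L^2(\F)$
in such a way that $[w]_I=\varphi^{1/4}w\varphi^{1/4}$. This gives the continuity.
H\"older's inequality gives
$$
\|[w^V]_I\|\leq\|\varphi^{1/4}V^{1/2}\|_4^2=\|\varphi^{1/4}V\varphi^{1/4}\|_2
=(1+c_\lambda)^{1/2}\|[V]_I\| .
$$

Now let $\xi\neq0$. Its Jordan decomposition in $L^2(\F)$ provides a positive unit
vector $\zeta$ with $|\langle\zeta,\xi\rangle|\geq\|\xi\|/2$. Approximate $\zeta$ by a
unit vector $\varphi^{1/4}x\varphi^{1/4}$ with $x\geq0$, and put $V=\E(x)$. Since $\E$
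preserves $\varphi$, we have $\|[V]_I\|\leq1$. Since $x\leq CV$, we can write
$x=V^{1/2}x'V^{1/2}$ with $\|x'\|\leq C$. Only the corner $x_{10}=(x'_{10})^V$
contributes to the scalar product with $\xi$, and the claim follows.
\end{proof}

Fix $B\Subset Q$ with inner distance $\ell$. Denote the inclusion (\ref{twoint}) by
$\M\subset\hat\M$ and its conditional expectation by $\varepsilon$. By the split
property, $\M=\A(B)\bar\otimes\A(Q')$.

We recall the structure of $\hat\M$ from \cite{KLM}. Realize $\pi_\lambda$ on $\H$,
localized in $Q'$, and let $\bar\pi_\lambda$ be a conjugate localized in $B$. Let
$R_\lambda\in\hat\M$ be an isometry intertwining the identity with
$\bar\pi_\lambda\pi_\lambda$, with $R_0=1$. Every $Z\in\hat\M$ has a unique expansion
\begin{equation}\label{expansion}
Z=\sum_\lambda x_\lambda R_\lambda,\qquad x_\lambda\in\M,\quad
\|x_\lambda\|\leq C\|Z\|,\quad x_0=\varepsilon(Z).
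\end{equation}
For $a\in\A(B)$ and $b\in\A(Q')$ we have $abR_\lambda=z^*y$, where
$$
y=aR_\lambda\in\X_\lambda(B),\qquad z=b^*\in\X_\lambda(Q').
$$
So the operators $z^*y$ with $y\in\X_\lambda(B)$ and $z\in\X_\lambda(Q')$ span a
$\sigma$-weakly dense subspace of $\hat\M$. By (\ref{heat}),
\begin{equation}\label{pairing}
\omega(z^*y)=\langle[z]_{Q'},u_1e^{-\ell L_0}u_2[y]_B\rangle .
\end{equation}
Finally, $\Phi=(\omega\otimes\id)\circ\varepsilon$ is a normal faithful conditional
expectation of $\hat\M$ onto $\A(Q')$.

We shall use the theorem of Henriques and Tener \cite{HT} that
$\Tr\,e^{-\ell L_0}<\infty$ for all $\ell>0$ in the vacuum sector of any conformal
net. This is its only use in the paper, and for the Virasoro nets the statement is
elementary.

\begin{lemma}\label{lem:trace}
The operator $e^{-\ell L_0}$ is of trace class in every irreducible sector. The
relative entropy on $\hat\M$ satisfies
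$$
S(\omega\,|\,\omega\circ\Phi)\leq\log\sum_\lambda c_\lambda\Tr_\lambda e^{-2\ell L_0}.
$$
\end{lemma}
\begin{proof}
Put $\psi=\omega\circ\Phi=(\omega\otimes\omega)\circ\varepsilon$, and let
$Z_i=z_i^*y_i$, $i=1,2$, be as above, in sectors $\lambda_i$. Consider the map
$m\mapsto\varepsilon(y_1^*my_2)$ on the operators $m:\H_{\lambda_2}\to\H_{\lambda_1}$
intertwining $\A(Q)$. Its slices by normal functionals on $\A(B)$ are normal
$\A(Q')$-bimodule maps. By Frobenius reciprocity they vanish if
$\lambda_1\neq\lambda_2$, and are multiples of $\E_\lambda$ if
$\lambda_1=\lambda_2=\lambda$. In the latter case, evaluation at $m=1$ gives
$\varepsilon(y_1^*my_2)=y_1^*y_2\,\E_\lambda(m)$. The same holds with the two intervals
exchanged. Therefore
\begin{align*}
\psi(Z_1^*Z_2)&=c_\lambda^{-1}
\langle\Delta_{Q'}^{1/2}z_2\Omega,\Delta_{Q'}^{1/2}z_1\Omega\rangle
\langle y_1\Omega,y_2\Omega\rangle,\\
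\psi(Z_2Z_1^*)&=c_\lambda^{-1}\langle z_2\Omega,z_1\Omega\rangle
\langle\Delta_B^{1/2}y_1\Omega,\Delta_B^{1/2}y_2\Omega\rangle,
\end{align*}
and different sectors are orthogonal for both forms.

The span of the $z^*y$ is $\sigma$-strongly$^*$ dense, so it gives a core for the
square root of the modular operator of $\psi$. The two formulas thus identify this
modular operator with $\bigoplus_\lambda\overline{\Delta_{Q'}^{-1}}\otimes\Delta_B$,
where the bar denotes the conjugate Hilbert space. It follows that
$$
\psi^{1/4}z^*y\,\psi^{1/4}\mapsto c_\lambda^{-1/2}\,\overline{[z]_{Q'}}\otimes[y]_B
$$
is a unitary from $L^2(\hat\M)$ onto $\bigoplus_\lambda\overline\H_\lambda\otimes\H_\lambda$.

Only $\lambda=0$ contributes to $\omega\circ\varepsilon$. So by (\ref{pairing}) and
\cite{HT}, $\omega\circ\varepsilon=\psi^{1/4}k_0\psi^{1/4}$ for a positive
$k_0\in L^2(\hat\M)$. The Pimsner--Popa inequality gives
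$\omega\leq\mu\,\omega\circ\varepsilon$. Hence $\omega=\psi^{1/4}k\psi^{1/4}$, where
$k=k_0^{1/2}vk_0^{1/2}$ for some $v\in\hat\M$. Thus $k\in L^2(\hat\M)$, and
(\ref{pairing}) yields
$$
\sum_\lambda c_\lambda\Tr_\lambda e^{-2\ell L_0}=\|k\|_2^2<\infty .
$$
As $\ell>0$ is arbitrary, this is the first claim. The number $\log\|k\|_2^2$ is the
sandwiched R\'enyi divergence of order two, which dominates the relative entropy
\cite{Jen}.
\end{proof}

\section{Removing small sets}\label{sec:small}

For a compact set $F\subset Q$, let $\R(F,Q)=\A(Q\setminus F)'$. This algebra
contains $\A(Q')$, and we want to show that the two coincide when $F$ is small.
Define
\begin{equation}\label{def:t}
t(F,Q)=\inf_\Psi\ \sup_{Z,V}\
\big|\omega\big(V^{1/2}(Z-\Psi(Z))V^{1/2}\big)\big| .
\end{equation}
Here $\Psi$ runs over the conditional expectations of $\R(F,Q)$ onto $\A(Q')$,
$Z$ over the unit ball of $\R(F,Q)$, and $V$ over the positive elements of $\A(Q')$
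with $\|[V]_{Q'}\|\leq1$. Expectations exist, since we may restrict $\Phi$.

Clearly $t$ increases with $F$, and $t(\emptyset,Q)=0$. Also $t\leq2$, because
$\omega(V)=\langle\Omega,[V]_{Q'}\rangle\leq1$.

\begin{lemma}\label{lem:zero}
Suppose that there are expectations $\Psi_n$ such that
$\omega(V^{1/2}(Z-\Psi_n(Z))V^{1/2})\to0$ for all $Z$ and $V$; for example, suppose
that $t(F,Q)=0$. Then $\A(Q\setminus F)=\A(Q)$.
\end{lemma}
\begin{proof}
Let $Z_\infty\in\A(Q')$ be a weak limit point of $\Psi_n(Z)$. For $b=u|b|$ in $\A(Q')$,
apply the assumption to $u^*Zu$ and a multiple of $b^*b$. It gives
$\langle b\Omega,(Z-Z_\infty)b\Omega\rangle=0$. By the Reeh--Schlieder theorem,
$Z=Z_\infty$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $P\subset Q$ be an interval whose endpoints are not in $F$. Every expectation
$\Psi_1:\R(F\cap P,P)\to\A(P')$ maps $\R(F,Q)$ onto $\R(F\setminus P,Q)$, and
$$
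t(F,Q)\leq t(F\cap P,P)+t(F\setminus P,Q).
$$
\end{lemma}
\begin{proof}
Let $Z\in\R(F,Q)$. Then $\Psi_1(Z)$ commutes with $\A(P)$. By the bimodule property it
also commutes with $\A(Q\setminus(F\cup\overline P))$. By strong additivity it lies
in $\R(F\setminus P,Q)$, an algebra on which $\Psi_1$ is the identity.

If $\Psi_2$ is an expectation for $(F\setminus P,Q)$, then $\Psi_2\Psi_1$ is one for
$(F,Q)$. Write
$$
Z-\Psi_2\Psi_1(Z)=\big(Z-\Psi_1(Z)\big)+\big(\Psi_1(Z)-\Psi_2\Psi_1(Z)\big),
$$
and note that $\|[V]_{P'}\|\leq\|[V]_{Q'}\|$ by (\ref{mono}).
\end{proof}

The next lemma is the reason for using the weights $V$ in (\ref{def:t}). It is
essential that the estimate is linear in $t(F,B)$.

\begin{lemma}\label{lem:contract}
If $F\subset B\Subset Q$ and the inner distance is $\ell$, then
$$
t(F,Q)\leq C\Big(\sum_\lambda\Tr_\lambda e^{-\ell L_0}-1\Big)\,t(F,B).
$$
The factor in front of $t(F,B)$ tends to zero as $\ell\to\infty$.
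\end{lemma}
\begin{proof}
We first show that if $y\in\X_\lambda(B)$ also intertwines $\A(B\setminus F)$, then
\begin{equation}\label{amplitude}
|\langle e,[y]_B\rangle|\leq C\|y\|\,t(F,B)
\end{equation}
for every unit vector $e\in\H_\lambda$, where $e\perp\Omega$ is required if $\lambda=0$.

Let $\Psi$ be an expectation for $(F,B)$. For $w\in\X_\lambda(B')$ and positive
$V\in\A(B')$, we have $w^*y\in\R(F,B)$ and
$$
\omega(V^{1/2}w^*yV^{1/2})=\langle w^V\Omega,y\Omega\rangle
=\langle[w^V]_{B'},[y]_B\rangle .
$$

Suppose that $\lambda\neq0$, and choose a unitary $w_0\in\X_\lambda(B')$. The operator
$\Psi(w_0^*y)\in\A(B')$ intertwines the vacuum representation with
$w_0^*\pi_\lambda(\cdot)w_0$, both on $\A(B')$ and on $\A(B)$. By strong additivity it is
a global intertwiner, so it vanishes. Since $\X_\lambda(B')=w_0\A(B')$, we get
$\Psi(w^*y)=0$ for all $w$. Now Lemma \ref{lem:norming} gives (\ref{amplitude}).

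If $\lambda=0$, then $\Psi(y)$ lies in the centre of $\A(B')$, so it is a scalar
$\gamma$. Thus $w^*y-\Psi(w^*y)=w^*(y-\gamma)$. The same lemma bounds the norm of
$[y]_B-\gamma\Omega$, and (\ref{amplitude}) follows again.

We now estimate $t(F,Q)$, using the expectation $\Phi$. Take $Z$ and $V$ as in
(\ref{def:t}), and expand $Z$ by (\ref{expansion}). In the sector $\lambda$ write
$$
u_1e^{-\ell L_0}u_2=\sum_k s_k\,f_k\langle e_k,\cdot\,\rangle
$$
with orthonormal bases $(e_k)$ and $(f_k)$. For $\lambda=0$ we choose
$e_0=f_0=\Omega$ and $s_0=1$. By Lemma \ref{lem:norming},
$$
m_k(b)=\langle[(b^*)^V]_{Q'},f_k\rangle
$$
is a normal functional on $\A(Q')$ of norm at most $C$. We claim that for $x\in\M$,
\begin{equation}\label{slices}
\omega(V^{1/2}xR_\lambda V^{1/2})=
\sum_k s_k\,\big\langle e_k,[(\id\otimes m_k)(x)R_\lambda]_B\big\rangle .
\end{equation}
For $x=ab$ this is (\ref{pairing}), applied to $y=aR_\lambda$ and $z=(b^*)^V$. Both sides
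are normal in $x$, because $\sum s_k<\infty$. This proves the claim.

Put $y_k=(\id\otimes m_k)(x_\lambda)R_\lambda$, so that $\|y_k\|\leq C$. Let
$a\in\A(B\setminus F)$. It commutes with $Z$, so the uniqueness in (\ref{expansion})
gives $ax_\lambda=x_\lambda\bar\pi_\lambda(a)$. Hence $ay_k=y_ka$. Since $\pi_\lambda$ is the
identity on $\A(B)$, the estimate (\ref{amplitude}) applies to $y_k$.

Finally, take $x=x_\lambda$ in (\ref{slices}) and sum over $\lambda$. The term with
$\lambda=0$ and $k=0$ is exactly $\omega(V^{1/2}\Phi(Z)V^{1/2})$. Every other term is at
most $Cs_k\,t(F,B)$ in absolute value.
\end{proof}

The hyperbolic length of a closed subinterval $K\subset Q$ will be denoted by $|K|_Q$.
It is M\"obius invariant, and for $Q=\RR_+$ it equals $\int_K dx/x$.

\begin{proposition}\label{prop:content}
There is an $\alpha\in(0,1)$ with the following property. If $K$ is the union of
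finitely many disjoint, nondegenerate closed intervals $K_j\subset Q$, then
$$
t(K,Q)\leq8\,\Theta(K,Q)^2,\qquad\text{where }\ \Theta(K,Q)=\sum_j|K_j|_Q^\alpha .
$$
\end{proposition}
\begin{proof}
Use the coordinate $u=\log x$, in which $Q$ is the whole line and $|\cdot|_Q$ is the
usual length. By Lemma \ref{lem:contract} there is a $\delta>0$ such that
\begin{equation}\label{tenth}
t(F,Q)\leq\tfrac1{10}\,t(F,B)\qquad\text{whenever }F\subset B,\ |\overline B|_Q\leq2\delta .
\end{equation}
Choose $\alpha$ so small that
$$
2^{-1/\alpha}\leq\frac\delta2,\qquad
\frac4\delta\int_0^\delta\Big(\big(1+\tfrac2s\big)^\alpha-1\Big)ds\leq\frac1{10}.
$$
These choices depend only on $\A$.

Let $M$ be the supremum of $t(K\cap P,P)/\Theta(K\cap P,P)^2$ over the intervals
$P\subset Q$ that meet $K$ and have no endpoint in $K$. It is finite, because
$|K_j|_P\geq|K_j|_Q$. We shall show that each of these ratios is at most
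$\max(8,0.85M)$, which implies $M\leq8$. The argument is the same for every $P$, so we
write it for $P=Q$.

Put $\Theta=\Theta(K,Q)$. If $\Theta\geq1/2$, then $t\leq2\leq8\Theta^2$. So assume that
$\Theta<1/2$. Then $\sum|K_j|_Q\leq\Theta^{1/\alpha}\leq\delta/2$.

Choose a median $m$: the $K_j$ contained in $(-\infty,m)$ contribute at most $\Theta/2$,
and so do those contained in $(m,\infty)$. For $0<s<\delta$, cut the line into
$$
P_-=(-\infty,m-s),\qquad B=(m-s,m+s),\qquad P_+=(m+s,\infty).
$$
The set $S$ of those $s$ for which $m\pm s\notin K$ has measure at least $\delta/2$. Let
$D_j(s)$ be the distance of $K_j$ from the two cut points.

In the coordinate $u$, the hyperbolic density of an interval $(a,b)$ is
$$
\frac1{1-e^{a-u}}+\frac1{e^{b-u}-1}\leq1+\frac1{u-a}+\frac1{b-u},
$$
also when $a$ or $b$ is infinite. Hence, in the piece which contains it, $K_j$ has
hyperbolic length at most $(1+2/D_j(s))|K_j|_Q$.

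Now $D_j(s)$ is the distance of $s$ from the interval $\{|u-m|:u\in K_j\}$. By the
choice of $\alpha$, the average of $(1+2/D_j(s))^\alpha-1$ over $S$ is therefore at most
$1/10$. So there is an $s\in S$ for which cutting increases the total weight by at most
$\Theta/10$. For this $s$,
$$
\Theta(K\cap P_\pm,P_\pm)\leq0.6\,\Theta,\qquad\Theta(K\cap B,B)\leq1.1\,\Theta .
$$
Applying Lemma \ref{lem:sub} twice, and then (\ref{tenth}), we obtain
\begin{align*}
t(K,Q)&\leq t(K\cap P_-,P_-)+t(K\cap P_+,P_+)+\tfrac1{10}\,t(K\cap B,B)\\
&\leq(0.36+0.36+0.121)\,M\Theta^2\leq0.85\,M\Theta^2 .\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:small}
Every closed set $E$ of zero $\alpha$-dimensional Hausdorff measure is removable.
\end{corollary}
\begin{proof}
Since $E$ has empty interior, by additivity it is enough to consider intervals $Q$ whose
endpoints are not in $E$. Then $F=E\cap Q$ is compact. It can be covered by finitely
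many closed intervals in $Q$ with arbitrarily small $\sum|K_j|_Q^\alpha$. Merging those
that intersect does not increase this sum. Thus $t(F,Q)=0$, and Lemma \ref{lem:zero}
applies.
\end{proof}

The exponent $\alpha$ is not explicit. For evenly spread sets we can say more.

\begin{proposition}\label{prop:example}
If $h=h_\A\leq1/2$, there is a removable Cantor set of dimension $2h/(1+2h)$.
\end{proposition}
\begin{proof}
Start from $E_0=[0,1]$. Suppose that $E_{k-1}$ consists of $N_{k-1}$ closed intervals of
length $r_{k-1}$. Divide each of them into $M_k$ cells of length $d_k=r_{k-1}/M_k$, and
put $N_k=M_kN_{k-1}$. To form $E_k$, keep from each cell the concentric closed interval of
length
$$
r_k=d_k\,(kN_k)^{-1/(2h)} .
$$
Let $M_k$ grow so fast that $\log(kN_{k-1}/r_{k-1})=o(\log M_k)$, and set $E=\bigcap E_k$.

With $\beta=2h/(1+2h)$ we have $N_k=r_k^{-\beta+o(1)}$, so $\dim E\leq\beta$. The natural
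probability measure on $E$ gives an interval of length $s\in[r_k,r_{k-1}]$ a mass of at
most $3\max(1,s/d_k)/N_k\leq s^{\beta-o(1)}$. Hence $\dim E=\beta$.

Let $Q$ have its endpoints outside $E$. For large $k$, every cell of the $k$-th step that
meets $Q$ is contained in $Q$. Remove the components of $E_k\cap Q$ one at a time, using
for each of them the expectation $\Phi$ that belongs to the component and its cell. By
Lemma \ref{lem:sub}, the composite is an expectation $\Psi_k$ of $\R(E_k\cap Q,Q)$ onto
$\A(Q')$.

For a normal faithful expectation $\Phi$ onto a subalgebra $\mathcal N$, and a normal
state $\chi$ of $\mathcal N$, one has the chain rule \cite[Theorem 5.15]{OP}
$$
S(\omega\,|\,\chi\circ\Phi)=S(\omega\,|\,\omega\circ\Phi)+S(\omega|_{\mathcal N}\,|\,\chi).
$$
At each step the inner distance is $\log(d_k/r_k)$. So by the monotonicity of relative
entropy and Lemma \ref{lem:trace},
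$$
S(\omega\,|\,\omega\circ\Psi_k)\leq CN_k(r_k/d_k)^{2h}=C/k .
$$
By Pinsker's inequality, $\omega-\omega\circ\Psi_k$ tends to zero in norm on
$\R(E\cap Q,Q)$. Now apply Lemma \ref{lem:zero}.
\end{proof}

\section{From a gap to a finite index}\label{sec:gap}

In this section $\A$ is only assumed to be strongly additive. We work with the net
$\B=\A\otimes\A$, and $U$, $T$, $\Omega$ refer to this net. The flip of the two factors is
denoted by $\tau$. It fixes the operators $U(\gamma)$.

Let $\M=\B(\RR_+)$, with modular conjugation $J$. The space $\H\otimes\H$ is identified
with $L^2(\M)$, and its natural cone with the positive elements. Let $r$ be the reflection
$x\mapsto-x$. The diffeomorphism symmetry of a strongly additive net is unique \cite{CW}.
Therefore $JU(\gamma)J=U(r\gamma r)$ up to a phase, and $JT(f)J=T(f\circ r)$.

In particular, let $\gamma$ commute with $r$ and preserve $\RR_+$. With a suitable phase,
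$U(\gamma)$ normalizes the factor $\M$ and commutes with $J$. So up to a sign it is the
canonical implementation of an automorphism of $\M$.

The following inequality is familiar from noncommutative Dirichlet forms; cf.\ \cite{Cip}.

\begin{lemma}\label{lem:dirichlet}
Let $f=f\circ r\geq0$, and choose $C_f$ so that $A=T(f)+C_f\geq0$. Let
$\xi\in D(A^{1/2})$, and let $\zeta$ be the vector of the natural cone which induces the
same functional on $\M$ as $\xi$. Then $\zeta\in D(A^{1/2})$ and
$\|A^{1/2}\zeta\|^2\leq2\|A^{1/2}\xi\|^2$.
\end{lemma}
\begin{proof}
By (\ref{markov}), we have
$e^{-sL_0}\Delta^{1/4}x\Omega=\Delta^{1/4}U(g_s)xU(g_s)^*\Omega$ for $x\in\M$. So
$e^{-sL_0}$ is completely positive on $L^2(\M)$.

If $f>0$, a diffeomorphism commuting with $r$ and preserving $\RR_+$ takes a constant
vector field to $f$. Hence $e^{-sT(f)}$ is completely positive, too. For general $f$, the
operators $T(f+\epsilon)\geq-C_f$ converge to $T(f)$ on a common core as
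$\epsilon\downarrow0$. So the semigroups converge strongly, and $e^{-sA}$ is completely
positive.

We have $\zeta=|\xi^*|$, and the two matrices
$$
\begin{pmatrix}|\xi^*|&\pm\xi\\ \pm\xi^*&|\xi|\end{pmatrix}
$$
are positive. Apply $e^{-sA}$ to one of them and take the scalar product with the other.
This gives
$$
2\langle\xi,e^{-sA}\xi\rangle\leq
\langle\zeta,e^{-sA}\zeta\rangle+\langle|\xi|,e^{-sA}|\xi|\rangle
\leq\langle\zeta,e^{-sA}\zeta\rangle+\|\xi\|^2 .
$$
Thus $\langle\zeta,(1-e^{-sA})\zeta\rangle\leq2\langle\xi,(1-e^{-sA})\xi\rangle$. Divide by
$s$ and let $s\downarrow0$.
\end{proof}

\begin{proposition}\label{prop:gap}
If $\A$ is strongly additive and $h_\A>0$, then $\A$ is completely rational.
\end{proposition}
\begin{proof}
{\it The twisted soliton.} We recall a construction of \cite{LX}. An interval $I$ has two
preimages $I_1,I_2$ under $z\mapsto z^2$. By diffeomorphism covariance and the split
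property, a branch of the square root on $I$ gives an isomorphism
$$
\Pi_I:\B(I)\to\A(I_1)\vee\A(I_2).
$$
These isomorphisms are compatible with inclusions, and a change of the branch composes
$\Pi_I$ with $\tau$. Each $\Pi_I$ is implemented by a unitary $\H\otimes\H\to\H$.

Fix a branch on $\RR$. Let $W$ implement $\Pi$ on the complement of $[\frac12,2]$, for the
branch which agrees with the fixed one to the left of $\frac12$. On $\RR$, set
$\sigma=W^*\Pi(\cdot)W$. Then $\sigma$ is the identity to the left of $\frac12$ and the flip
to the right of $2$, and $\sigma(\M)\subset\M$. The inclusion
$\sigma(\M)\subset\M=\sigma(\M')'$ is unitarily equivalent to the two-interval inclusion of
$\A$ for two opposite quarter circles.

For $n\geq3$, let $K_n=[-1-\frac1n,-1+\frac1n]$. Let $\tilde W_n$ implement $\Pi$ on the
complement of $K_n$, for the branch which agrees with the fixed one to the right of $K_n$.
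The unitary $W_n=W^*\tilde W_n$ then has the following properties:
\begin{itemize}
\item $W_nxW_n^*=\sigma(x)$ for $x\in\M$;
\item ${\rm Ad}\,W_n$ is the identity on the arc from $K_n$ through $0$ to $\frac12$;
\item ${\rm Ad}\,W_n$ is the flip on the arc from $2$ through $\infty$ to $K_n$.
\end{itemize}
Put $\xi_n=W_n\Omega$. Let $\zeta_n$ be the vector of the natural cone which induces the
same state on $\M$.

\smallskip
{\it The doubled representation.} Let $j={\rm Ad}\,J$ and $\pi=\sigma\circ j\sigma j$. On
$\RR_+$ this is $\sigma$, and on $\RR_-$ it is $j\sigma j$. It is the identity for
$|x|<\frac12$ and the flip for $|x|>2$. So $\tau\pi$ is an endomorphism localized in a bounded
interval. By diffeomorphism covariance it is transportable, and therefore $\pi$ extends to a
representation of $\B$ on the circle.

The conformal Hamiltonian $L_0^\pi$ is the sum of the commuting conformal Hamiltonians of two
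representations of $\A$. Its spectrum is thus contained in $\{0\}\cup[h_0,\infty)$, where
$h_0=\min(1,h_\A)>0$. We shall show that it has a nontrivial kernel.

\smallskip
{\it The vectors $\zeta_n$ have bounded energy.} Choose a smooth $f_+$ with $0\leq f_+\leq1$,
supported in $\RR_+$ and equal to $1$ near $[\frac12,2]$. Put $f_-=f_+\circ r$ and
$f=1-f_+-f_-$. Then
$$
T_\pi(f)=T(f),\qquad T_\pi(f_+)=\sigma(T(f_+)),\qquad T_\pi(f_-)=J\sigma(T(f_+))J,
$$
and all three operators are bounded from below.

The spectral measure of $\sigma(T(f_+))$ in $\zeta_n$ is the same as in $\xi_n$. This in turn is
the spectral measure of $T(f_+)$ in $\Omega$, which has mean zero. Since $J\zeta_n=\zeta_n$, the
same holds for $T_\pi(f_-)$.

Moreover, $W_n$ commutes with $T(f)$, so the mean of $T(f)$ in $\xi_n$ is zero. By Lemma
\ref{lem:dirichlet}, its mean in $\zeta_n$ is at most $C_f$.

The form sum of the three operators is a self-adjoint extension of $L_0^\pi$, and hence
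coincides with it. We conclude that
\begin{equation}\label{energy}
\|(L_0^\pi)^{1/2}\zeta_n\|^2\leq C_f\qquad\text{for all }n .
\end{equation}

\smallskip
{\it The vectors $\zeta_n$ are almost invariant under dilations.} Fix $t$, and let
$\delta_t(x)=e^tx$. Choose a diffeomorphism $k$ which commutes with $r$, agrees with $\delta_t$
near $0$ and $\infty$, and is the identity near $\pm[\frac12,2]$. Then $\delta_t=k\,g\,(rgr)$
with $g$ supported in $\RR_+$. So up to a phase,
$$
U_\pi(\delta_t)=U(k)\,v\,JvJ,\qquad\text{where }v=\sigma(U(g))\in\M .
$$
In particular, $U_\pi(\delta_t)\zeta_n$ lies in the natural cone up to a phase. It induces the
same state on $\M$ as
$$
U(k)v\,\xi_n=W_nU(k)U(g)\Omega=W_nu\,\Omega .
$$
Here $u$ is a unitary in $\M'$. Indeed, $kg\delta_t^{-1}$ is supported in $\RR_-$, and
$U(\delta_t)\Omega=\Omega$.

By strong additivity, the algebras $\B(\RR_-\setminus K_n)$ increase to $\M'$. So there are
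unitaries $u_n\in\B(\RR_-\setminus K_n)$ with $u_n\Omega\to u\Omega$. Since $W_nu_nW_n^*\in\M'$,
the vector $W_nu_n\Omega$ induces the same state on $\M$ as $\zeta_n$.

Hence the states of $\zeta_n$ and $U_\pi(\delta_t)\zeta_n$ on $\M$ approach each other in norm. The
Powers--St{\o}rmer inequality gives
\begin{equation}\label{almost}
|\langle\zeta_n,U_\pi(\delta_t)\zeta_n\rangle|\to1\qquad(n\to\infty).
\end{equation}

\smallskip
{\it Conclusion.} By (\ref{energy}), the left hand side of (\ref{almost}) is at most
$$
\|p_RU_\pi(\delta_t)p_R\|+2\sqrt{C_f/R}.
$$
If $L_0^\pi\geq h_0$, then by (\ref{decay}) this can be made smaller than $1/2$, by choosing first
$R$ and then $t$. This contradicts (\ref{almost}).

So $\pi$ has an invariant vector, and it contains the vacuum representation. That is, there is an
isometry $S$ with
$$
Sx=\sigma(x)S,\qquad S\,JxJ=J\sigma(x)J\,S\qquad(x\in\M).
$$
By the second relation, $S^*\M S$ commutes with $\M'$. By the first one,
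$x\mapsto\sigma(S^*xS)$ is then a normal conditional expectation of $\M$ onto $\sigma(\M)$.

Thus the two-interval inclusion has a normal conditional expectation. So has its commutant
inclusion, which is obtained from it by a rotation. Both inclusions are irreducible, by strong
additivity. Hence the expectations are faithful, and operator valued weights are unique up to a
scalar. In particular, the operator valued weight dual to the first expectation \cite{Kos} is a
multiple of the second expectation. It is therefore bounded, which means that $\mu<\infty$.
\end{proof}

\section{Complete rationality, and the restriction to $G_E$}

\begin{theorem}\label{main}
For a conformal net $\A$, the following are equivalent.
\begin{itemize}
\item[(i)] $\A$ is completely rational.
\item[(ii)] There is an $\alpha>0$ such that every closed set $E$ with $\dim E<\alpha$ is removable.
\item[(iii)] Some closed set $E$ with $\dim E>0$ is removable.
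\item[(iv)] $\A$ is strongly additive and $h_\A>0$.
\end{itemize}
If these conditions hold and $h_\A\leq1/2$, then
$$
\frac{2h_\A}{1+2h_\A}\ \leq\ \sup\{\dim E:\ E\text{ removable}\}\ \leq\ 2h_\A .
$$
\end{theorem}
\begin{proof}
By Corollary \ref{cor:small}, (i) implies (ii), and (ii) clearly implies (iii).

Assume (iii). Each point of $E$ is removable, so by covariance $\A$ is strongly additive. A
non-vacuum sector with lowest energy $h<\frac12\dim E$ would contradict Prop.~\ref{prop:cap}. Hence
$2h_\A\geq\dim E$. This proves (iv), and also the upper bound.

Finally, (iv) implies (i) by Prop.~\ref{prop:gap}, and the lower bound is Prop.~\ref{prop:example}.
\end{proof}

We return to the group. For an admissible pair $(c,h)$ with $c>0$, let $U^c_h$ be the irreducible
positive energy representation of $\diff$ with central charge $c$ and lowest energy $h$. Let $G_E$
be the subgroup that fixes every point of the closed set $E$.

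\begin{corollary}\label{cor:diff}
Let $c<1$. Then:
\begin{itemize}
\item[(a)] There is an $\alpha(c)>0$ such that, whenever $\dim E<\alpha(c)$, the restrictions
$U^c_h|_{G_E}$ are irreducible and pairwise inequivalent. The same conclusion holds for some Cantor
set of dimension $(1-c)/(5-c)$.
\item[(b)] If $E$ has positive $\frac{1-c}4$-capacity, in particular if $\dim E>\frac{1-c}4$, then
$U^c_h|_{G_E}$ is reducible for every $h$.
\end{itemize}
If instead $c\geq1$ and $\dim E>0$, then $U^c_h|_{G_E}$ is reducible for every $h$.
\end{corollary}
\begin{proof}
Let $\A$ be the Virasoro net with central charge $c$. Its irreducible sectors are exactly the
$\pi_h$ given by the representations $U^c_h$ \cite{Car,W17}. So $h_\A=0$ for $c\geq1$.

For $c=1-\frac6{m(m+1)}$ the net is completely rational \cite{KL}. The admissible lowest energies are
of the form $\frac{n^2-1}{4m(m+1)}$ with integer $n$, and $n=2$ occurs. Hence
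$$
h_\A=\frac3{4m(m+1)}=\frac{1-c}8 .
$$

If $I$ is disjoint from $E$, then $G_E$ contains the diffeomorphisms with compact support in $I$.
These generate $\A(I)$. They also form a perfect group, so a projective equivalence on $G_E$
intertwines $\A(I)$ exactly, without phases. When $E$ is removable, such an equivalence, as well as
any operator commuting with $U^c_h(G_E)$, is therefore an intertwiner of the whole net. Now (a)
follows from Corollary \ref{cor:small} and Prop.~\ref{prop:example}.

In the remaining cases Prop.~\ref{prop:cap} applies. Let $E_0\subset E$ be the perfect set it
provides. If $\gamma\in G_E$, then $\gamma-\id$ vanishes to infinite order on $E_0$. Multiply it by
cutoff functions which vanish near $E_0$, equal $1$ at distance greater than $1/n$ from $E_0$, and
have $k$-th derivatives of size $O(n^k)$. This shows that $\gamma$ is a $C^\infty$ limit of
diffeomorphisms with compact support in $S^1\setminus E_0$.

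Hence $U^c_h(G_E)$ lies in the von Neumann algebra generated by the $\pi_h(\A(I))$ with
$I\subset S^1\setminus E_0$. By Prop.~\ref{prop:cap}, this algebra is reducible.
\end{proof}

\end{document}
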